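# Odd-primary Real orientations of Lubin–Tate spectra

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $\Gamma$ be a formal group of height $h$ over a perfect field $\kappa$ of characteristic $p$, and let $W=W(\kappa)$. The group $\operatorname{Aut}(\Gamma)$ acts on the Lubin–Tate spectrum $E=E(\kappa,\Gamma)$ by $E_\infty$-maps [GH]. If it contains a subgroup $C_p$, then $h=n(p-1)$ for an integer $n$.

### Previous results

For $p=2$, Hahn and Shi [HS] proved that $E$ is Real orientable. This led to descriptions of the action of cyclic 2-groups on $E_*$ [BHSZ]. It also led to periodicity theorems for $E^{hK}$ for all finite subgroups $K$ [D+]. That paper asks for the period in general and answers the question at $p=2$.

For odd $p$, Hahn, Senger and Wilson [HSW] introduced the analogue of a Real orientation, a *$\mu_p$-orientation*. They constructed one for the Honda formal group of height $p-1$. Their Question 1 asks which Lubin–Tate theories of height $n(p-1)$ are $\mu_p$-orientable. They expected that $n\ge2$ would have to wait for a description of the $C_p$-action on $E_*$.

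The action and its fixed points are known at height $p-1$ by work of Hopkins and Miller; see [N, Ray]. Hill, Hopkins and Ravenel have announced the $C_p$-calculation at all heights [R], but I know of no complete written proof. The action of $C_9$ at height 6 is used in the recent solution of the 3-primary Kervaire problem described in [O].

### New results

**Theorem A.** *Let $A$ be a $p$-local $E_\infty$-ring with a $C_p$-action, whose homotopy is concentrated in degrees divisible by $2(p-1)$. Then $A$ is $\mu_p$-orientable if and only if $\operatorname{tr}(1)=p$ in $\pi_0A^{hC_p}$.*

**Theorem B.** *For every prime $p$, every $(\kappa,\Gamma)$ and every $C_p\subset\operatorname{Aut}(\Gamma)$, the spectra $E$ and $\tau_{\ge0}E$ are $\mu_p$-orientable.*

This answers the question of Hahn, Senger and Wilson. The proof needs no description of the action. Instead, it produces one.

**Theorem C.** *Let $p$ be odd and $K\subset\operatorname{Aut}(\Gamma)$ finite. There is a $K$-stable free $W$-submodule $\mathcal M\subset E_{-2}$ of rank $h$ such that*
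$$\operatorname{Sym}_W(\mathcal M)[\mathfrak d^{-1}]^\wedge\xrightarrow{\ \cong\ }E_*.$$
*Here $\mathfrak d$ is the product of the $K$-translates of an element of $\mathcal M$ invertible in $E_*$. The completion is degreewise, at the preimage of the graded maximal ideal.*

**Theorem D.** *Let $p$ be odd, $h=n(p-1)$, and $K\subset\operatorname{Aut}(\Gamma)$ finite. Then $\pi_*E^{hK}$ has a unit in degree $2p^n|K|$. For $K=C_p$, this is the least positive degree of a unit.*

Theorem 5.1 determines the whole $C_p$-Tate spectral sequence. That calculation and the case $K=C_p$ of Theorems C and D belong to the announced programme of Hill, Hopkins and Ravenel, so there I claim only the proofs. I do not claim that the period is minimal for general $K$.

### Method

Our argument resembles the one by which Ullman [U] proved Hill's conjectures on slices. He uses only regular slice cells and disposes of the induced ones. What remains is concentrated over $G$, where the slice filtration is the Postnikov filtration stretched by $|G|$.

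We work with $(\mathbb{CP}^\infty)^p$, all of whose cells are regular slice cells. Orientability amounts to a certain Euler class being a transfer, so induced cells carry no obstruction. The norm stretches the filtration by $p$, so it does not see the obstruction on a top fixed cell. Computing the norm of the Euler class in two ways then forces that obstruction to vanish.

### Conventions

Put $G=\langle g\rangle=C_p$. A *$G$-ring* is a $p$-local $E_\infty$-ring with $G$-action, regarded as a cofree genuine spectrum. An equivariant class is therefore invertible whenever its underlying class is.

Representations and bundles are complex, while integers in gradings are real dimensions. Let $\rho=\mathbb C[G]$ and $\bar\rho=\rho-\mathbb C$. For a virtual $G$-bundle $V$ on $Z$, write
$$A^V(Z)=\pi_0\Gamma(Z;S^V\wedge A),\qquad A^V_G(Z)=\pi_0\Gamma(Z;S^V\wedge A)^{hG},\qquad \pi_V^GA=A_G^{-V}(\mathrm{pt}).$$
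We write $\operatorname{res}$ and $\operatorname{tr}$ for restriction and transfer, and put
$$[G]=\operatorname{tr}(1),\qquad \operatorname{Tr}y=\sum_j g^jy,\qquad \mathbf n(y)=\prod_j g^jy.$$
The Euler class is $e(V)\in A_G^V(Z)$, and $a=e(\bar\rho)$. A complex orientation $x$ gives each line bundle $L$ an invertible Thom class $U\in A^{2-L}(Z)$ with $x(L)=U\operatorname{res}e(L)$.

The indexed product [HHR] gives a norm $N:A^V(Z)\to A_G^{V\otimes\rho}(Z)$ with the following standard properties.

- **(N1)** It is natural and multiplicative, $\operatorname{res}N=\mathbf n$, and $N(gy)=N(y)$. The last identity holds because translation by $g$ lies in the connected group $\operatorname{Aut}_G(\rho)$.
- **(N2)** $N(\sum y_i)=\sum N(y_i)+\operatorname{tr}\big(\sum_w\prod_jg^jy_{w(j)}\big)$. Here $w$ runs over representatives of the cyclic orbits of nonconstant words of length $p$.
- **(N3)** $N(\operatorname{res}e(V))=e(V\otimes\rho)$, since a smash product of zero sections is a zero section.

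For any cyclic $p$-group $H$, the norm from the trivial group is likewise an $H$-invariant ring homomorphism modulo transfers from proper subgroups.

## 2. The orientation criterion

In this section $A$ is a $G$-ring with even homotopy, and $x$ is a complex orientation.

Let $I\subset\mathbb Z[G]$ be the augmentation ideal. Put
$$X=K(\mathbb Z[G],2)=(\mathbb{CP}^\infty)^p,\qquad Y=K(I,2),\qquad D=\operatorname{fib}(G_+\wedge S^2\to S^2).$$
The space $Y$ is the $\mathbb{CP}^\infty_{\mu_p}$ of [HSW]. It is Borel equivalent to the circle bundle $S(L)$, where $L$ is the tensor product of the $p$ universal line bundles on $X$. The spectrum $D$ is the bottom cell of $Y$, and $\pi_2D=I$. A *$\mu_p$-orientation* is a $G$-map $\Sigma^\infty Y\to D\wedge A$ restricting to the unit on $D$.

Let $X_d$ be the $2d$-skeleton of the product cell structure on $X$. Its cells come in free orbits, except for one fixed cell $S^{k\rho}$ for each $k$ with $pk\le d$.

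Let $x_0$ be $x$ on the factor indexed by $1\in G$, and put $x_j=g^jx_0$. Then $A^*(X)=A^*[[x_0,\dots,x_{p-1}]]$. The notation $x_0+\cdots$ means $x_0$ plus terms of degree at least two in these variables.

For an equivariant $A$-module $B$, the classes $N(x_0)^k$ and the free orbits of monomials split $F(X_{d+},B)$ equivariantly, as one checks on underlying homotopy. Thus, for a virtual representation $V$, every class in $B_G^V(X_d)$ is uniquely
$$\sum_{pk\le d}c_kN(x_0)^k+\operatorname{tr}(\sigma),\tag{2.1}$$
where $\sigma$ is a combination of chosen representatives of the free orbits of monomials. Restriction between skeleta is surjective, and (2.1) also holds for $d=\infty$. Moreover,
$$N(x_0)^j=0\ \text{ on }X_d\quad\text{if }pj>d,\tag{2.2}$$
because this class is pulled back from $(\mathbb{CP}^\infty/\mathbb{CP}^{j-1})^{\wedge p}$.

**Lemma 2.1.** *The following are equivalent.*

1. *$A$ is $\mu_p$-orientable.*
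2. *Some $f=x_0+\cdots\in A^2(X)$ satisfies $\operatorname{tr}(f)|_Y=0$.*
3. *For each $d\ge1$, some $f_d=x_0+\cdots\in A^2(X_d)$ satisfies $e(L)=\operatorname{tr}(f_dU^{-1})$ on $X_d$.*

*Proof.* (1)⇔(2). A reduced class $f\in A^2(Y)$ is the same as a $G$-map $\Sigma^\infty Y\to G_+\wedge S^2\wedge A$. This map lifts to $D\wedge A$ exactly when $\operatorname{tr}f=0$. The lift induces the unit $I\to I\otimes A_0$ on $\pi_2$ exactly when $f$ has linear term $x_0|_Y$.

In that case its restriction to $D$ extends to an $A$-linear self-equivalence of $D\wedge A$. Composing with the inverse gives an orientation. Finally, $A^*(Y)=A^*(X)/(x(L))$, so $f$ extends to $X$ with linear term $x_0$.

(2)⇒(3). The Gysin sequence gives $\operatorname{tr}f=\tilde Ue(L)$ with $\tilde U\in A_G^{2-L}(X)$. Both $\operatorname{Tr}f$ and $x(L)$ have linear term $\sum x_j$, so $U^{-1}\operatorname{res}\tilde U$ has constant term 1. Hence $\tilde U$ is invertible and $e(L)=\operatorname{tr}(f\operatorname{res}\tilde U^{-1})$.

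(3)⇒(2). On the circle bundle over $X_d$, the bundle $L$ is trivialized, $e(L)=0$ and $U=1$. So $\operatorname{tr}f_d$ vanishes there. As above, $\operatorname{tr}f_d=\tilde U_de(L)$ with $\tilde U_d$ invertible.

By (2.1), the tower $A_G^{2-L}(X_d)$ therefore has surjective maps. Extend $\tilde U_1$ to a class $\tilde U$ on $X$. The class $\tilde Ue(L)$ is a transfer on every skeleton, so all its coefficients $c_k$ in (2.1) are transfers. On $X_1$ it equals $\operatorname{tr}(x_0)$. Hence $\tilde Ue(L)=\operatorname{tr}f$ with $f=x_0+\cdots$, and this vanishes on $Y$. ∎

For $d=pk$, the bundle $L$ is equivariantly trivial over the top fixed cell of $X_d$. That cell gives a map
$$\iota:\pi^G_{k\rho-2}A\to A_G^L(X_d).$$
The following identity is the main step.

**Proposition 2.2.** *Let $d=pk>0$. Suppose that $e(L)=\operatorname{tr}(f)+\iota(c)$ on $X_d$, where $Uf=x_0+\cdots$. Then*
$$ac\,N(x_0)^k=(p-[G])\,N(Uf)\quad\text{in }A_G^\rho(X_d).$$

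*Proof.* Put $\epsilon=\operatorname{res}\iota(c)$, so that $\operatorname{res}e(L)=\operatorname{Tr}f+\epsilon$. The class $\epsilon$ is a multiple of $\mathbf n(x_0)^k$, so on $X_d$ it annihilates every conjugate of $f$. Also $N(\epsilon)$ is a multiple of $N(x_0)^{pk}$, which vanishes by (2.2). Properties (N1)–(N3) now give
$$e(L)\,e(L\otimes\bar\rho)=N(\operatorname{Tr}f)=pN(f)+\operatorname{tr}Q(f,gf,\dots,g^{p-1}f),$$
where $Q\in\mathbb Z[F_0,\dots,F_{p-1}]$ satisfies $(\sum F_j)^p=p\prod F_j+\operatorname{Tr}Q$.

On the other hand, the hypothesis and Frobenius reciprocity give
$$e(L)\,e(L\otimes\bar\rho)=\operatorname{tr}\big(f(\operatorname{Tr}f)^{p-1}\big)+\iota(c)\,e(L\otimes\bar\rho).$$

The polynomial $Q+\prod F_j-F_0(\sum F_j)^{p-1}$ has trace zero. In an integral permutation module, every element of trace zero lies in the image of $g-1$. So the value of this polynomial at $F_j=g^jf$ has zero transfer. Since $\operatorname{tr}\mathbf n(f)=[G]N(f)$, subtracting the two equations gives
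$$\iota(c)\,e(L\otimes\bar\rho)=(p-[G])N(f).$$

Multiply by $N(U)$. On the fixed cell, which is an equivariantly contractible disc, $e(L\otimes\bar\rho)N(U)$ equals $a$. The class of that cell is $N(x_0)^k$. This proves the formula. ∎

**Proof of Theorem A.** Suppose $A$ is orientable. Apply the proposition with $k=1$ and $c=0$. On $X_p$ we have $N(Uf)\equiv N(x_0)$ modulo transfers, by (N2) and (2.2). Since $p-[G]$ annihilates transfers, $(p-[G])N(x_0)=0$. Hence $p=[G]$ by (2.1).

Conversely, suppose $p=[G]$. We prove condition (3) by induction on $d$. For $d=1$ it follows by comparing underlying classes on the single free orbit of 2-cells.

For $d\ge2$, extend a solution from $X_{d-1}$ to $X_d$. The error is supported on the top cells. Its components on free orbits are transfers, which we absorb into the solution. This finishes the step unless $d=pk$. In that case we are left with
$$e(L)=\operatorname{tr}f+\iota(c),\qquad Uf=x_0+\cdots.$$

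*Case 1: $k\equiv1\pmod{p-1}$.* Proposition 2.2 and (2.1) give $ac=0$. So $c$ lifts to $\pi^G_{k\rho-2}(S(\bar\rho)_+\wedge A)$. The sphere $S(\bar\rho)$ has free cells in dimensions $0\le j\le2p-3$, and a $j$-cell contributes $\pi_{2(pk-1)-j}A$. Since $p-1$ divides $pk-1$, these groups vanish for $j>0$. Thus $c$ is a transfer, and we absorb it into $f$.

*Case 2: $k\not\equiv1\pmod{p-1}$.* Let $r>0$ be a primitive root modulo $p$. Raising all homogeneous coordinates to the $r$th power gives a cellular $G$-map $X\to X$ that pulls $L$ back to $L^{\otimes r}$. The fibrewise power map $S^L\to S^{L^{\otimes r}}$ is a $p$-local equivalence preserving Euler classes.

Pullback followed by the inverse of this equivalence defines an operator $\psi$ on $A_G^L(X_d)$ and on $A^L(X_d)$. It fixes $e(L)$, commutes with transfers, and preserves the linear term of $f$. Moreover,
$$\psi\iota(c)=\iota\big(r^{-1}N(r^k)c\big),\qquad N(r^k)\equiv r^k\pmod{[G]}.$$
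So $(r^{k-1}-1)\iota(c)$ is $\operatorname{tr}(f-\psi f)$ plus the transfer of a class supported on the top cell. As $r^{k-1}-1$ is a $p$-local unit, we can again absorb $\iota(c)$ without changing the linear term of $f$. ∎

## 3. Lubin–Tate spectra

Fix a complex orientation $x$ of $\tau_{\ge0}E$. Let $F$ be the formal group law over $E_*$, and let $\mathfrak m$ be the graded maximal ideal.

Let $H\subset\operatorname{Aut}(\Gamma)$ be cyclic of order $p^l>1$, with generator $g_H$. Put
$$e_H=(p-1)p^{l-1},\qquad n_H=h/e_H.$$
Write $g_Hx=\gamma(x)\in E_*[[x]]$, and let $J_H$ be the ideal generated by $(g_H-1)E_*$.

**Lemma 3.1.**

1. *We have $p\in J_H\subset\mathfrak m$.*
2. *Modulo $\mathfrak m$, the series $\gamma(x)-x$ has order exactly $p^{n_H}$.*
3. *The ideal $\mathfrak m$ is generated by $J_H$ and the coefficients of $\gamma(x)-x$ in degrees less than $p^{n_H}$.*
4. *A coefficient of $\gamma(x)-x$ whose degree is not a power of $p$ lies in the ideal generated by $J_H$ and the lower coefficients.*

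*Proof.* Since $\kappa^\times$ has no $p$-torsion, $H$ acts trivially on $E_*/\mathfrak m$. So $J_H\subset\mathfrak m$.

Over $E_*/J_H$, the series $\gamma$ is a strict automorphism of $F$. Its reduction modulo $\mathfrak m$ is a root of the $p^l$th cyclotomic polynomial, because $\operatorname{End}(\Gamma)$ is a domain. Endomorphisms of a deformation are determined by their reductions [LT], so $\gamma$ is a root too. Taking linear terms gives $p\in J_H$.

The endomorphism $\varpi(x)=\gamma(x)-_Fx$ is a unit multiple of the series $\gamma(x)-x$. In $\mathbb Z[\zeta_{p^l}]$, the prime $p$ is a unit times $(\zeta_{p^l}-1)^{e_H}$. So $[p]$ is the $e_H$-fold iterate of $\varpi$ composed with an automorphism. Comparing heights proves (2).

Over any quotient in which $\varpi$ has order at least $p^{n_H}$, the series $[p]$ has order at least $p^h$, so $\mathfrak m$ maps to zero. This proves (3).

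The lowest term $cx^j$ of an endomorphism satisfies $c\big((x+y)^j-x^j-y^j\big)=0$. Over an $\mathbb F_p$-algebra this forces $c=0$ unless $j$ is a power of $p$, which proves (4). ∎

The next lemma uses a coefficient of a coordinate change to bound an Euler class. This device appears, for $C_9$ at height 6, in the work described in [O].

**Lemma 3.2.** *Let $\lambda$ be a character of $H$ of order $p$, and put $M_H=|H|(p^{n_H}-1)+1$. Then $e(\lambda)^{M_H}=0$ in $\pi_\star^HE$.*

*Proof.* Let $R=N_e^H(\tau_{\ge0}E)$ be the genuine norm. It is a connective commutative $H$-ring, and its underlying ring maps equivariantly to $E$. Orient the underlying ring by $x$ on one factor, and write $g_Hx=\tilde\gamma(x)$. This series lifts $\gamma$.

For a finite complex $Z$ with trivial action, the norm followed by geometric fixed points is an $H$-invariant ring homomorphism
$$\phi:R^{2*}(Z)\to(\Phi^HR)^{2*}(Z).$$
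It takes $x$ to a complex orientation on each $\mathbb{CP}^m$. Applying it to $g_Hx=\tilde\gamma(x)$ shows that $\phi$ kills every coefficient of $\tilde\gamma(x)-x$.

Let $c$ be the coefficient of $x^{p^{n_H}}$. Then $N(c)\in\pi_V^HR$ with $\dim_{\mathbb R}V=2M_H-2$. Its image $\phi(c)$ in $\pi_V^H(S^{\infty\lambda}\wedge R)$ is zero. The cofibre of $S^{M_H\lambda}\wedge R\to S^{\infty\lambda}\wedge R$ is $(2M_H+1)$-connective, so $e(\lambda)^{M_H}N(c)=0$. By Lemma 3.1(2), $N(c)$ becomes a unit in $E$. ∎

**Proposition 3.3.** *We have $[G]=p$ in $\pi_0E^{hG}$.*

*Proof.* Let $P_k=\mathbb P(\rho^{\oplus k})$, with hyperplane bundle $O$ and Thom class $U$ for $O$. Since $TP_k\oplus\mathbb C\cong O\otimes\rho^{\oplus k}$, the class $N(U)^{-k}$ defines a pushforward
$$\textstyle\int_k:E_G^V(P_k)\to E_G^{V+2-k\rho}(\mathrm{pt}).$$
It is $\pi_\star^GE$-linear and preserves transfers. Put $y_k=\int_k1\in\pi^G_{k\rho-2}E$ and
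$$\zeta=N(x(O))=e(O\otimes\rho)N(U).$$
The submanifold $P_{k-1}$ is the transverse zero locus of an equivariant section of $O\otimes\rho$. Hence $\int_{k+j}\zeta^j=y_k$.

*Step 1: $ay_1=p-[G]$.* The class $y_1$ comes from the same construction in the genuine spectrum $N_e^GMU$. Both geometric fixed point spectra of the cofibre of $S\to N_e^GMU$ are 2-connective, so $\pi_0^GN_e^GMU$ is the Burnside ring.

The element $ay_1$ has underlying degree 0. Its degree on geometric fixed points is $p$, because $P_1$ has $p$ fixed points and each contributes $+1$ with the complex orientations. These are the two degrees of $p-[G]$.

*Step 2: finiteness.* Through $N$, the group
$$\mathcal Q=\bigoplus_{k\in\mathbb Z}\pi^G_{k\rho-2}E\,/\operatorname{im}(\operatorname{tr})$$
is a graded $E_*$-module. We claim that each graded piece is finitely generated over $E_0$.

By Lemma 3.2, $\pi_V^GE$ injects into $E_G^{-V}(S(M_G\lambda))$. So its homotopy fixed point filtration is finite. The filtration quotients of $\mathcal Q$ are subquotients of groups $\hat H^s(G;E_t)$, on which $r\in E_0$ acts by $\mathbf n(r)$.

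These groups are finitely generated over $E_0^G/p$. That ring is complete Noetherian local with perfect residue field, so it is finite over its subring of $p$th powers. Since $\mathbf n(r)=r^p$ for invariant $r$, the claim follows.

*Step 3: $y_1$ is a transfer.* By Lemma 3.1(2) and Weierstrass preparation, $gx-x$ is a unit times a polynomial
$$x^m+b_1x^{m-1}+\dots+b_m,\qquad m=p^n,\quad b_j\in\mathfrak m.$$
Modulo transfers, $N$ is a ring homomorphism that kills $gx-x$. Apply it on $P_{k+m}$ and integrate. This gives
$$y_k+\sum_{j=1}^mN(b_j)\,y_{k+j}=0\quad\text{in }\mathcal Q,\qquad k\ge1.$$
So the submodule $\mathcal Q'$ generated by the $y_k$ satisfies $\mathcal Q'=\mathfrak m\mathcal Q'$. By Step 2 and Nakayama's lemma it is zero.

Thus $y_1$ is a transfer. Since $\operatorname{res}a=0$, we get $p-[G]=ay_1=0$. ∎

**Proof of Theorem B.** Let $C\subset\mathbb Z_p^\times$ be the central subgroup of order $p-1$, and put $A=\tau_{\ge0}(E^{hC})$. Its homotopy is concentrated in degrees divisible by $2(p-1)$. Also
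$$\pi_0A^{hG}=\pi_0E^{h(C\times G)}=(\pi_0E^{hG})^C,$$
so $[G]=p$ in this ring. Theorem A orients $A$, and the maps $A\to\tau_{\ge0}E\to E$ orient the other two rings. ∎

## 4. Linearity of the action

From now on $p$ is odd. Choose an orientation $\omega$ of $\tau_{\ge0}E$. Let $\delta:X\to Y$ be induced by $1-g^{-1}:\mathbb Z[G]\to I$. Since $1-g^{-1}$ generates $I$, the expansion (2.1) can be written
$$\delta^*\omega=\sum_{k\ge1}\omega_kN(x_0)^k+\operatorname{tr}\big((1-g^{-1})\otimes\sigma\big),$$
with $\omega_k\in\pi^G_{k\rho}(D\wedge\tau_{\ge0}E)$ and $\sigma=x_0+\cdots$.

The composite of $\delta$ with the diagonal $\mathbb{CP}^\infty\to X$ is equivariantly null. So, for a coordinate $s=x+\cdots$, we have on every $\mathbb{CP}^m$
$$\sum_{k\ge1}\omega_kN(x)^k+\operatorname{tr}\big((1-g^{-1})\otimes s\big)=0.\tag{4.1}$$

The invariant element $\operatorname{res}\omega_k\in I\otimes E_{2pk-2}$ has the form $\sum_jg^j\otimes g^jw_k$ with $\operatorname{Tr}w_k=0$. Restrict (4.1) and take the coefficient of $1\in G$. The result is
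$$gs-s=\sum_{k\ge1}w_k\,\mathbf n(x)^k.$$

Modulo $J_G$, the left side is $s(\gamma(x))-s(x)$, a unit multiple of $\gamma(x)-x$. Also $\mathbf n(x)$ has leading term $x^p$. So, modulo $J_G$, the coefficients of $\gamma(x)-x$ in degrees less than $p(k+1)$ generate the ideal $(w_1,\dots,w_k)$. Lemma 3.1 now gives
$$w_{p^{n-1}}\in E_*^\times,\qquad \mathfrak m=J_G+(w_1,w_p,\dots,w_{p^{n-2}}).\tag{4.2}$$

Choose a unit $u\in E_2$ and put
$$z_i=w_{p^{i-1}}\,\mathbf n(u)^{-p^{i-1}}\in E_{-2},\qquad 1\le i\le n.$$
These elements have trace zero.

**Proof of Theorem C.** Let $T$ be the degree $-2$ part of $E_*/(p,\mathfrak m^2)$. It has dimension $h$ over $\kappa$, and the image of $\mathfrak m$ in it is a hyperplane.

The ring $E_*$ is generated by $E_{-2}$ and the inverse of a unit in $E_{-2}$. So $J_H$ is generated by $(g_H-1)E_{-2}$, and its image in $T$ is $(g_H-1)T$. Lemma 3.1(3) and (4) give
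$$\dim T/(g_H-1)T\le n_H.\tag{4.3}$$
By (4.2), the $z_i$ span $T/(g-1)T$, so they generate $T$ over $\kappa[G]$. Hence $Z=\ker(\operatorname{Tr}:E_{-2}\to E_{-2})$ surjects onto $T$.

Suppose $p$ divides $|K|$. The kernel $P$ of the derivative $K\to\kappa^\times$ is a normal Sylow $p$-subgroup. It is cyclic, being a $p$-subgroup of a division algebra with $p$ odd. Take $G$ to be its subgroup of order $p$, and put
$$\Lambda=W[K]/(1+g+\dots+g^{p-1}).$$
Then $Z\to T$ is a surjection of $\Lambda$-modules.

The module $T$ has dimension $n_Pe_P$. By (4.3), it is generated by $n_P$ elements over $\kappa[P]/(\operatorname{Tr})\cong\kappa[t]/t^{e_P}$. It is therefore free over that ring. Averaging over $K/P$ shows that $T$ is projective over $\Lambda/p$.

By lifting idempotents, choose a finitely generated projective $\Lambda$-module $\mathcal M$ with $\mathcal M/p\cong T$. Lift $\mathcal M\to T$ to a map $\mathcal M\to Z$. If $p\nmid|K|$, do the same with $\Lambda=W[K]$ and $Z=E_{-2}$.

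In both cases $\mathcal M$ has a $W$-basis $v_1,\dots,v_h$ such that $v_h$ maps to a unit and $p,v_1/v_h,\dots,v_{h-1}/v_h$ form a regular system of parameters of $E_0$. Thus
$$E_*=W[[v_1/v_h,\dots,v_{h-1}/v_h]][v_h^{\pm1}],$$
which is the assertion. ∎

For $K=G$, counting ranks shows that we may take $\mathcal M=\bigoplus_{i=1}^n\big(W[G]/(\operatorname{Tr})\big)z_i$.

## 5. The Tate spectral sequence

For a $G$-ring $B$, put $\Phi_t(B)=(\tau_{\ge t}B)^{tG}$. This is the Tate construction on the regular slice tower, and it is a filtered $E_\infty$-ring. Its spectral sequence starts with
$$\pi_m\operatorname{gr}_t=\hat H^{t-m}(G;\pi_tB),$$
and $d_r$ raises $t$ by $r-1$. Let $b\in\hat H^{-2}(G;\mathbb Z)$ be the inverse of the first Chern class of a nontrivial character. The symbol $\doteq$ means equality up to $\mathbb F_p^\times$.

Take $B=E$. The Tate construction inverts $S^{2k}\to S^{k\rho}$ and $S^1\to D$. This gives two families of permanent cycles.

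- For $r\in E_{2k}$, the class $N(r)$ lifts uniquely to $\tau_{\ge2pk}E$. It gives $\varphi(r)\in\pi_{2k}\Phi_{2pk}$, represented by $\pm\mathbf n(r)b^{-k(p-1)}$.
- The class $\omega_k$ lifts uniquely to $D\wedge\tau_{\ge2pk-2}E$. It gives $\theta_k\in\pi_{2k-1}\Phi_{2pk-2}$, represented up to $\mathbb F_p^\times$ by $[w_k]b^{-k(p-1)}$, where $[w_k]\in\hat H^{-1}$.

For $1\le i\le n$, put
$$q_i=p^{i-1},\qquad r_i=2(p^i-1),\qquad h_i=\theta_{q_i},\qquad \nu_i=\varphi(w_{q_i}).$$
By §4,
$$\bar R:=E_*/J_G=\kappa[[z_1/z_n,\dots,z_{n-1}/z_n]][z_n^{\pm1}].$$

**Theorem 5.1.** *The $E_2$-page is $\bar R[b^{\pm1}]\otimes\Lambda(h_1,\dots,h_n)$, where $\bar R$ acts through $\varphi$. The ring $\bar R$ and the $h_i$ consist of permanent cycles. The differentials are generated by*
$$d_{r_i+1}(b^{q_i})\doteq h_i,\qquad d_{(p-1)r_i+1}\big(h_ib^{(p-1)q_i}\big)\doteq\nu_i,\qquad 1\le i\le n.$$

We need two lemmas. Let $\partial:\pi_*\operatorname{gr}_0\to\pi_{*-1}\Phi_1$ be the boundary map.

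**Lemma 5.2.** *For every $j\ge0$, we have $\partial(b^{p^j})\doteq\theta_{p^j}$ in $\pi_*\Phi_1$. In particular, $b^{p^j}$ lifts to $\Phi_0/\Phi_{2p^{j+1}-2}$, with boundary $\doteq\theta_{p^j}$.*

*Proof.* Apply $D\wedge F(\mathbb{CP}^m,-)$, using pointed maps, to $\tau_{\ge1}E\to\tau_{\ge0}E\to HE_0$. Call the resulting cofibre sequence $Z'\to Z\to Z''$.

By (4.1), the two classes
$$\sum\omega_kN(x)^k\in\pi_0(Z')^{hG},\qquad -(1-g^{-1})\otimes s\in\pi_0Z_{hG}$$
have the same image in $\pi_0Z^{hG}$. Consider the $3\times3$ diagram of orbits, fixed points and Tate constructions. It yields a class $\eta\in\pi_1(Z'')^{tG}$ whose boundaries in $\pi_0(Z')^{tG}$ and $\pi_0Z''_{hG}$ are, up to sign, the images of these two classes.

The second boundary map is injective, because $Z''$ has no homotopy in positive degrees. Also $1-g^{-1}$ generates
$$H_0(G;I)=\hat H^{-1}(G;I)\cong\hat H^{-2}(G;\mathbb Z).$$
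So, after identifying $D$ with $S^1$ in the Tate construction, $\eta\doteq b\bar x$. Here $\bar x$ generates $H^2(\mathbb{CP}^m;\mathbb Z)$. The first boundary then reads
$$\partial(b\bar x)\doteq\sum_k\theta_k\xi^k,\tag{5.1}$$
where $\xi\in\Phi_0^2(\mathbb{CP}^m)$ is the image of $N(x)$.

The class $\xi$ restricts to the unit on $\mathbb{CP}^1$. Its powers therefore give a basis for the cohomology of $\mathbb{CP}^m$ with coefficients in any $\Phi_0$-module. By (N3), its image in $\operatorname{gr}_0$ is
$$\frac{\prod_{j\in\mathbb F_p}(\bar x+jb^{-1})}{\prod_{j\ne0}jb^{-1}}=\bar x-b^{p-1}\bar x^p.$$
Hence $b\bar x=\sum_{j\ge0}(b\xi)^{p^j}$ in $\operatorname{gr}_0$. Now compare coefficients of $\xi^{p^j}$ in (5.1), with $m\ge p^j$. ∎

Let $D_j$ denote the $j$th extended power. The lowest nonzero $p$-local homotopy group of $D_pS^{2q-1}$ is $\mathbb Z/p$, in degree $2pq-2$. A generator defines an operation $\Theta:\pi_{2q-1}\to\pi_{2pq-2}$ on $E_\infty$-rings. The next lemma is a form of Kudo's transgression argument; compare [M].

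**Lemma 5.3.** *Let $\Phi$ be a $p$-local filtered $E_\infty$-ring and $r\ge1$. Suppose $y\in\pi_{2q}\operatorname{gr}_0$ lifts to $\Phi_0/\Phi_r$, with boundary represented by $v\in\pi_{2q-1}\operatorname{gr}_r$.*

1. *The class $vy^{p-1}$ survives to page $(p-1)r+1$, where its differential is $\doteq\Theta(v)$.*
2. *If $p=0$ in $\pi_0\Phi_0$, then $y^p$ lifts to $\Phi_0/\Phi_{pr}$.*

*Proof.* The lift is a filtered map $C\to\Phi$, where $C_t=S^{2q-1}$ for $0<t\le r$ and $C_t=0$ otherwise. The associated graded of $C$ is $S^{2q}$ in weight 0 and $S^{2q-1}$ in weight $r$.

Consider $D_pC\to\Phi$. The piece of $D_pC$ in weight $jr$ is $D_{p-j}S^{2q}\wedge D_jS^{2q-1}$. Localized at $p$, this is $S^{2pq-1}$ for $j=1$, where it represents $vy^{p-1}$. It vanishes for $2\le j<p$.

Since $(D_pC)_0=0$, there is a cofibre sequence
$$D_pS^{2q-1}\to(D_pC)_1\simeq\Sigma^{-1}D_pS^{2q}\to S^{2pq-1}.$$
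The middle term is $(2pq-2)$-connected, so the connecting map generates $\pi_{2pq-2}D_pS^{2q-1}$. This proves (1).

By the Leibniz rule, the bottom class in weight 0 has boundary $p$ times a generator in $(D_pC)_1/(D_pC)_{pr}=S^{2pq-1}$. Its image in $\pi_*(\Phi_1/\Phi_{pr})$ vanishes if $p=0$. This proves (2). ∎

**Proof of Theorem 5.1.** *The $E_2$-page.* Let $S$ be a ring with $G$-action, and let $S[G\cdot z]$ be the polynomial ring on a free orbit. Then
$$\hat H^*(G;S[G\cdot z])=\hat H^*(G;S)[\mathbf n(z)].$$
The nonzerodivisor $\operatorname{Tr}z$ acts as zero here, and the connecting map for the quotient by it sends $[z]$ to 1. So $\hat H^*(G;S[G\cdot z]/\operatorname{Tr}z)$ is free over this ring on 1 and $[z]$. By induction,
$$\hat H^*(G;\operatorname{Sym}\mathcal M)=\kappa[\mathbf n(z_1),\dots,\mathbf n(z_n),b^{\pm1}]\otimes\Lambda([z_1],\dots,[z_n]).$$
Inverting $\mathbf n(z_n)$ and completing at the $G$-stable maximal ideal are flat base changes over the ring of invariants. They commute with Tate cohomology and give the stated page.

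*The operation $\Theta$.* We claim that $\Theta(h_i)\doteq\nu_i$ in the associated graded. The graded $E_\infty$-ring $\bigoplus_t\Sigma^tHE_t$ lies in the heart of the diagonal $t$-structure, so it depends functorially on the graded ring $E_*$. We may therefore compute in $S=\mathbb Z_{(p)}[G\cdot w]/\operatorname{Tr}w$, with $w$ mapping to $w_{q_i}$.

The even Tate cohomology of $S$ in polynomial degree $p$ is $\mathbb F_p[b^{\pm1}]\,\mathbf n(w)$. So it suffices to show that the operation is nonzero.

Map $S$ to $\mathbb F_p[w]$ with trivial action. The class $h_i$ maps to $wb^j\alpha$ for some $j$ and some nonzero $\alpha\in H^1(G;\mathbb F_p)$. On $H^1$, the operation $\Theta$ is a unit times $\beta P^0=\beta$, the Bockstein. The Cartan formula gives
$$\Theta(wb^j\alpha)\doteq(wb^j)^p\beta\alpha\ne0.$$
This proves the claim.

*The differentials.* Lemmas 5.2 and 5.3(1) now give both displayed families. Suppose inductively that page $r_i+1$ is
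$$\bar R/(\nu_1,\dots,\nu_{i-1})\,[b^{\pm q_i}]\otimes\Lambda(h_i,\dots,h_n).\tag{5.2}$$
The first differential replaces the generators $b^{q_i}$ and $h_i$ by $b^{pq_i}$ and $h_ib^{(p-1)q_i}$. The former survives to page $2p^{i+1}-1>(p-1)r_i+1$. So the next nonzero differential is the second displayed one.

The element $\nu_i$ is a nonzerodivisor modulo its predecessors, so we obtain (5.2) for $i+1$. Finally $\nu_n$ is a unit, so the last page is zero. ∎

## 6. Periodicity

Call a virtual representation $V$ of $H$, of dimension zero, *orientable* for $B$ if some class in $\pi_0(S^V\wedge B)^{hH}$ restricts to 1. Orientable representations form a group and are preserved by restriction. Taking norms shows that they are preserved by induction. The use of induction to assemble periodicities follows [HHR, D+].

**Lemma 6.1.** *Let $B$ be a $G$-ring and $\lambda$ a nontrivial character with $e(\lambda)^M=0$. If $b^j$ lifts to $\Phi_0(B)/\Phi_{2M+1}(B)$, then $j(\rho-p\,\mathbb C)$ is orientable.*

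*Proof.* By connectivity, $\pi_0(S^{M\lambda}\wedge\tau_{\ge-2M}B)^{hG}=\pi_0(S^{M\lambda}\wedge B)^{hG}$. The Tate construction inverts $e(\lambda)$, so 1 maps to zero in $\pi_0\Phi_{-2M}$. By multiplicativity, $\Phi_{2M+1}\to\Phi_1$ is zero on homotopy. Hence $b^j$ lifts to $\Phi_0$.

For a nontrivial character $\chi$, the spectrum $Z=S^{j(\chi-\mathbb C)}\wedge\tau_{\ge0}B$ is connective. So $\pi_0Z^{hG}\to\pi_0Z^{tG}=\pi_{2j}\Phi_0$ is onto. After scaling by a $p$-local unit, we get a class in $\pi_0Z^{hG}$ whose restriction is 1 modulo traces. Subtracting a transfer makes the restriction 1. Now sum over $\chi$. ∎

**Proof of Theorem D.** *Step 1.* Let $H\subset\operatorname{Aut}(\Gamma)$ be cyclic of order $p^l>1$, with subgroup $H'$ of index $p$. We claim that
$$p^{n+l-1}\big(\mathbb C[H/H']-p\,\mathbb C\big)\tag{6.1}$$
is orientable for $E$. We apply Lemma 6.1 to the $H/H'$-ring $B=E^{hH'}$, with $M=M_H$ from Lemma 3.2.

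If $l=1$, then $2M+1=2p^{n+1}-2p+3\le2p^{n+1}-2$. Lemma 5.2 supplies the required lift of $b^{p^n}$.

Suppose $l\ge2$. Modulo proper transfers, the norm $N_e^H$ is a ring homomorphism that kills $J_H$. Since $p\in J_H$, the element $p\in\pi_0E^{hH}$ is a transfer from $H'$. Hence $p=0$ in $\pi_0\Phi_0(B)$.

Iterating Lemma 5.3(2) from $r=1$ lifts $b^{p^j}$ to $\Phi_0/\Phi_{p^j}$. Take $j=n+l-1$. Since $n=p^{l-1}n_H\ge n_H+2$, we have
$$p^j\ge3p^{n_H+l}\ge2M_H+1.$$
This proves the claim.

*Step 2.* Let $P$ be the cyclic Sylow $p$-subgroup of $K$. Induce (6.1) to $P$ and sum over the nontrivial subgroups $H\subset P$. The sum telescopes to $p^n(\mathbb C[P]-|P|\,\mathbb C)$.

It follows that $V=p^n(\mathbb C[K]-|K|\,\mathbb C)$ is orientable over $P$. Transferring to $K$ and dividing by $[K:P]$ shows that $V$ is orientable over $K$. The product of its orientation with $N_e^K(u)^{p^n}$ is a unit in $\pi_{2p^n|K|}E^{hK}$.

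*Step 3: minimality for $C_p$.* A unit of $\pi_*E^{hG}$ gives an invertible permanent cycle $\epsilon\in\hat H^0(G;E_*)$. Modulo nilpotents it equals $\varphi(r)b^{(p-1)k}$ for a unit $r\in E_{2k}$, so its degree is $2pk$.

Suppose $k$ has $p$-adic valuation $i-1<n$. On the page (5.2), the difference $\epsilon-\varphi(r)b^{(p-1)k}$ is nilpotent and of even degree. So it lies in $(h_i,\dots,h_n)^2$. Modulo $(h_i,\dots,h_n)^3$, the differential $d_{r_i+1}\epsilon$ is therefore a unit times $h_i$, which is nonzero. This is a contradiction. Hence $p^n$ divides $k$, and the degree is a multiple of $2p^{n+1}$. ∎
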